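\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Hy}{\mathbf H^2}
\newcommand{\Sp}{\mathbf S}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\SLt}{\widetilde{\mathrm{SL}_2}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\sloppy

\title[Growth of the Seifert volume]{The virtual Seifert volume of a graph manifold grows linearly, cubically or exponentially}
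\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the largest Seifert volume of a covering of degree at most $d$ of a closed non-trivial graph manifold grows like $d$, like $d^3$, or exponentially in $d$, and we characterize the three cases topologically. In the linear case we find the exact rate, so the covering Seifert volume of every non-trivial graph manifold is determined. It follows that the growth is exponential for every closed orientable $3$-manifold of positive simplicial volume, which gives the order of growth for all closed orientable $3$-manifolds.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Seifert volume $SV(N)$ of a closed oriented $3$-manifold $N$, defined by Brooks and Goldman \cite{BG1,BG2}, is the largest absolute value of the volume of a representation of $\pi_1N$ into the identity component of the isometry group of $\SLt(\R)$. Like the simplicial volume $\|N\|$, it satisfies
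\begin{equation}\label{degree}
SV(M)\ge|\deg f|\,SV(N)\qquad\text{for every map } f\colon M\to N.
\end{equation}
Unlike the simplicial volume, it can make \eqref{degree} a strict inequality when $f$ is a covering \cite{DLW1}.

A prime $3$-manifold all of whose JSJ pieces are Seifert is a graph manifold. It is \emph{non-trivial} if no finite covering of it is a torus bundle or a Seifert manifold. Derbez and Wang \cite{DW2} proved that every closed non-trivial graph manifold has a finite covering with positive Seifert volume. To measure how large this volume can be, let $N'$ run over the finite coverings of $N$ and put
\[
SV_N(d)=\max_{[N':N]\le d}SV(N'),\qquad CSV(N)=\sup_{N'}\frac{SV(N')}{[N':N]}.
\]
The second quantity is the \emph{covering Seifert volume} of \cite{DLSW}.

\begin{question}[see {\cite[Section 8]{DLW1}} and the introductions of \cite{DLSW,DLW2}]\label{question}
How fast does $SV_N(d)$ grow? Which topological property separates the graph manifolds with finite $CSV$ from those with infinite $CSV$?
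\end{question}

We write $f\asymp g$ if $f(d)/g(d)$ stays between two positive constants, depending on $N$, for all large $d$. Take a non-empty family of disjoint, essential, pairwise non-isotopic simple closed curves on a closed oriented surface of genus at least $2$. A product of non-zero powers of the Dehn twists along these curves is a \emph{coherent multitwist} if all the exponents have the same sign. Our main result is the following.

\begin{theorem}\label{main}
Let $N$ be a closed non-trivial graph manifold.
\begin{enumerate}
\item If no finite covering of $N$ contains an embedded closed $\pi_1$-injective surface of negative Euler characteristic, then $0<CSV(N)<\infty$ and $SV_N(d)/d\to CSV(N)$.
\item If $N$ is finitely covered by the mapping torus of a coherent multitwist, then $SV_N(d)\asymp d^3$.
\item In all other cases, $\log SV_N(d)\asymp d$.
\end{enumerate}
In particular $CSV(N)$ is finite exactly in case {\rm(1)}.
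\end{theorem}

\begin{remark}
The closest earlier work is by Derbez, Liu and Wang \cite{DLW2}. They found a formula for the volume of a representation of a graph manifold group, together with Milnor--Wood inequalities. They deduced that $CSV$ is finite for the \emph{strictly diagonally dominant} graph manifolds. They also computed $CSV$ when the dual graph is a cycle with constant charges and constant intersection numbers, and found both finite and infinite values. They left the general case open.
\end{remark}

Derbez, Liu, Sun and Wang \cite{DLSW} proved that $SV_N(d)/d$ is unbounded when $\|N\|>0$. Case (3) and Sun's virtual domination theorem \cite{Su} give the true order of growth.

\begin{theorem}\label{simplicial}
If $N$ is a closed oriented $3$-manifold with $\|N\|>0$, then $\log SV_N(d)\asymp d$.
\end{theorem}

Say that $N$ has \emph{zero, linear, cubic} or \emph{exponential growth} if, respectively, $SV_N\equiv0$, $SV_N(d)\asymp d$, $SV_N(d)\asymp d^3$ or $\log SV_N(d)\asymp d$. The next statement completes the answer to Question \ref{question}.

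\begin{corollary}\label{all}
Every closed oriented $3$-manifold has zero, linear, cubic or exponential growth. The growth is linear for the geometry $\SLt(\R)$ and zero for the six other non-hyperbolic geometries. The growth of a connected sum is the fastest growth among its prime summands.
\end{corollary}

Derbez and Wang used their theorem to show that the set $\mathcal D(M,N)$ of degrees of maps from $M$ to a non-trivial graph manifold $N$ is finite. We can add the following.

\begin{corollary}\label{degrees}
Let $N$ be a closed non-trivial graph manifold.
\begin{enumerate}
\item[(a)] There is a constant $C$, depending only on $N$, such that $\mathcal D(M,N)\subset[-C^n,C^n]$ whenever $M$ has a triangulation with $n$ tetrahedra.
\item[(b)] If $M$ and $N$ belong to cases $(i)$ and $(j)$ of Theorem \ref{main}, with $i<j$, then $\mathcal D(M,N)=\{0\}$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} is derived from a statement in terms of gluing data, which also gives the value of $CSV$. As in \cite{DW1,DW2}, every closed non-trivial graph manifold has a finite covering with the following property:
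\begin{itemize}
\item[$(*)$] each JSJ piece $\Sigma_v$, $v\in V$, is a product $F_v\times\Sp^1$ with $F_v$ orientable of genus $g_v\ge2$, and the two sides of each JSJ torus lie in different pieces.
\end{itemize}
Since $CSV$ is multiplicative under coverings, it is enough to compute it for such manifolds. Put $\chi_v=-\chi(F_v)$. Let $k_v$ be the \emph{charge} of $\Sigma_v$, that is, the Euler number of $\Sigma_v$ filled along the fibers of its neighbors. Let $b_T$ be the intersection number of the two fibers in a JSJ torus $T$. Define a symmetric matrix $H$ on $\R^V$ by
\[
\ip{x}{Hx}=\sum_{v\in V}|k_v|\,x_v^2-2\sum_T\frac{x_vx_w}{|b_T|},
\]
where $T$ runs over the JSJ tori whose two sides $\Sigma_v,\Sigma_w$ satisfy $k_vk_w>0$. Let $H_\pm$ and $\chi_\pm$ be the restrictions of $H$ and of $\chi=(\chi_v)$ to $V_\pm=\{v:\pm k_v>0\}$. We say that $N$ has
\begin{itemize}
\item \emph{type} I if $H$ is positive definite;
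\item \emph{type} II if $H$ is positive semidefinite and singular, and $V=V_+$ or $V=V_-$;
\item \emph{type} III otherwise.
\end{itemize}

\begin{theorem}\label{matrix}
Let $N$ be a closed non-trivial graph manifold with property $(*)$. Then $N$ has linear, cubic or exponential growth according as it has type {\rm I}, {\rm II} or {\rm III}. In type {\rm I},
\[
\lim_{d\to\infty}\frac{SV_N(d)}d=CSV(N)=4\pi^2\max\bigl\{\ip{\chi_+}{H_+^{-1}\chi_+},\ \ip{\chi_-}{H_-^{-1}\chi_-}\bigr\},
\]
where an empty $V_\pm$ contributes $0$.
\end{theorem}

\begin{remark}
Suppose that $N$ consists of two pieces of genus $g$ glued along one torus, with $|b_T|=1$ and both charges equal to an integer $m\ge0$. For $m\ge2$ the formula gives $8\pi^2(2g-1)^2/(m-1)$, the value found in \cite{DLW2}. For $m=1$ and $m=0$, where \cite{DLW2} shows that $CSV(N)=\infty$, the growth is cubic and exponential respectively. We do not determine the optimal constants in types II and III.
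\end{remark}

The plan of the paper is the following.

Section \ref{S2} expresses the volume of a representation as the helicity of an exact $2$-form, and bounds it exponentially in the size of a triangulation.

Section \ref{S3} sets up coordinates on graph manifolds and builds the two kinds of finite coverings that we use.

Section \ref{S4} contains the proofs of the main results. By the formula of \cite{DLW2}, volumes are governed by the inverse of a matrix $E$ indexed by the JSJ pieces. Our main tool, Proposition \ref{realize}, says that the off-diagonal entries of $E$ can be multiplied by $n\times n$ matrices of bounded denominator and absolute row and column sums at most $1$, at the cost of a covering whose degree is only linear in $n$. Scalars give the sharp lower bound in type I. The averaging operator of a path gives the cubic bound in type II. A bidiagonal matrix with an exponentially large inverse gives the bound in type III.

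Unless the contrary is stated, manifolds are connected and oriented, and coverings are connected. We abbreviate $\mathrm{PSL}_2(\R)$ and $\SLt(\R)$ to $\PSL$ and $\SLt$.

\section{Volumes of representations of $3$-manifold groups}\label{S2}

\subsection{The volume as a helicity}\label{S2.1}
We refer to \cite{BG1,BG2} and \cite[Section 2]{DW2} for the Seifert volume, and to \cite{A} for helicity.

Let $M$ be a closed $3$-manifold. The \emph{helicity} of an exact $2$-form $\beta=\dd\alpha$ on $M$ is
\[
\Hel(\beta)=\int_M\alpha\wedge\beta .
\]
By Stokes' formula it does not depend on the primitive $\alpha$. Here forms and maps may be smooth, or piecewise smooth with respect to a triangulation.

Let $\omega$ be the area form of $\Hy$. The space $\SLt$ is the universal covering of the unit tangent bundle of $\Hy$, hence a line bundle over $\Hy$. The group $\mathrm{Iso}_e\SLt$ preserves its connection form $\theta$. With suitable signs, $\dd\theta$ is the pull-back of $\omega$ and $\theta\wedge\dd\theta$ is the volume form.

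Let $\phi\colon\pi_1M\to\PSL$ be a representation, and let $u\colon\widetilde M\to\Hy$ be any $\phi$-equivariant map on the universal covering. Then $u^*\omega$ descends to a closed form on $M$, and $u^*\omega/2\pi$ represents the real Euler class of $\phi$. So $u^*\omega$ is exact if and only if the Euler class is torsion, which is the condition for $\phi$ to lift to $\mathrm{Iso}_e\SLt$. In that case $u$ lifts to an equivariant map $\hat u\colon\widetilde M\to\SLt$, because the fibers are contractible. The form $\hat u^*\theta$ descends to a primitive of $u^*\omega$ on $M$. Therefore the volume of $\phi$ is
\begin{equation}\label{helicity}
\Vol(\phi)=\int_M\hat u^*(\theta\wedge\dd\theta)=\Hel(u^*\omega).
\end{equation}
The Seifert volume $SV(M)$ is the maximum of $|\Vol(\phi)|$ over all $\phi$ with torsion Euler class.

\begin{lemma}\label{growth}
Let $N'$ be a $D$-fold covering of a closed $3$-manifold $N$.
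\begin{enumerate}
\item[(i)] If there is a map $f\colon M\to N$ of non-zero degree, then $SV_M(d)\ge SV_N(d)$.
\item[(ii)] $SV_N(d)\le SV_{N'}(d)\le SV_N(Dd)$ and $CSV(N')=D\cdot CSV(N)$. In particular $N$ has zero, linear, cubic or exponential growth if and only if $N'$ does.
\item[(iii)] If $b_1(N')>0$, then $SV_N(d)\ge\lfloor d/D\rfloor SV(N')$, and $SV_N(d)/d\to CSV(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Pull back a finite covering of $N$ by $f$. The components of the pull-back map to this covering with degrees whose sum is $\deg f$. One of these degrees is non-zero, and \eqref{degree} applies.

(ii) The inequalities follow from (i) and the definition. For the equality, note that any two finite coverings have a common finite covering, and that by \eqref{degree} the ratio of $SV$ to the degree does not decrease in a further covering.

(iii) For the inequality, take a cyclic covering of $N'$ of degree $\lfloor d/D\rfloor$. It gives $\liminf SV_N(d)/d\ge SV(N')/D$. The same holds for all finite coverings of $N'$, so the lower limit is at least $CSV(N)$. Finally $SV_N(d)\le d\cdot CSV(N)$.
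\end{proof}

\subsection{Primitives of the area form}\label{S2.2}
For $x\in\Hy$, let $\lambda_x=(\cosh r-1)\,\dd\varphi$ in polar coordinates centered at $x$. For $x\in\partial\Hy$, let $\lambda_x=\dd X/Y$ in upper half-plane coordinates $X+iY$ with $x=\infty$. In both cases $\lambda_x$ is a smooth primitive of $\omega$ which vanishes along the geodesics through $x$, and $g^*\lambda_{gx}=\lambda_x$ for $g\in\PSL$. The integral of $\lambda_x$ along a geodesic segment $[y,z]$ is the signed area $A(x,y,z)$ of the triangle $(x,y,z)$. Its absolute value is at most $\pi$.

For $x,y\in\Hy$, put $A_{xy}=A(x,y,\cdot)$. The form $\lambda_x-\lambda_y$ is closed and $A_{xy}(z)=\int_{[y,z]}(\lambda_x-\lambda_y)$. Hence
\begin{equation}\label{area}
\dd A_{xy}=\lambda_x-\lambda_y,\qquad A_{xy}+A_{yz}+A_{zx}\equiv A(x,y,z).
\end{equation}
Indeed the left side of the second identity is constant by the first, and can be evaluated at $x$.

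A non-trivial $g\in\PSL$ has one or two fixed points in $\Hy\cup\partial\Hy$. Let $\lambda_g$ be the average of $\lambda_x$ over these points. Commuting non-trivial elements of $\PSL$ have the same fixed points, so we obtain:

\begin{lemma}\label{primitive}
For $g\ne1$, the form $\lambda_g$ is a primitive of $\omega$ whose integral along any geodesic segment has absolute value at most $\pi$. Moreover $k^*\lambda_{kgk^{-1}}=\lambda_g$ for $k\in\PSL$, and $\lambda_g=\lambda_{g'}$ if $g'\ne1$ commutes with $g$.
\end{lemma}

\subsection{An exponential upper bound}
The primitive used in the next proof is modeled on Whitney's elementary forms \cite{Wh}.

\begin{proposition}\label{upper}
If a closed $3$-manifold $M$ has a triangulation with $n$ tetrahedra, then $SV(M)\le24\pi^2n^23^n$. Consequently, for every closed $3$-manifold $N$ there is a constant $C$ with $SV_N(d)\le C^d$.
\end{proposition}

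\begin{proof}
Let $\phi$ have torsion Euler class. Assign equivariantly a point $x_i\in\Hy$ to each vertex $i$ of $\widetilde M$. On a simplex with barycentric coordinates $\tau_i$, let $u$ be the radial projection of $\sum\tau_ix_i$ to the hyperboloid model of $\Hy$. Put $\beta=u^*\omega$. The integral of $\beta$ over a triangle $ijk$ is $c_{ijk}=A(x_i,x_j,x_k)$.

Since $\beta$ is exact, the linear system
\[
y_{ij}+y_{jk}+y_{ki}=c_{ijk}
\]
has a solution $y$ among the real $1$-cochains of $M$. It has $2n$ equations. Each has three coefficients $\pm1$ and a right side bounded by $\pi$. Choose a maximal invertible square submatrix, of size $r\le2n$, and set the other unknowns equal to zero. Its determinant is a non-zero integer, and its cofactors are at most $3^{r/2}$ in absolute value by Hadamard's inequality. Cramer's rule thus gives a solution with $|y_{ij}|\le2\pi n3^n$.

On each simplex write $\lambda_i=u^*\lambda_{x_i}$ and $m_{ij}=y_{ij}-A_{x_ix_j}\circ u$, and define
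\[
\alpha=\sum_i\tau_i\lambda_i+\sum_{i,j}m_{ij}\,\tau_i\,\dd\tau_j .
\]
These forms agree on common faces and descend to $M$. By \eqref{area}, we have $\dd m_{ij}=\lambda_j-\lambda_i$, and $m_{ij}=m_{0j}-m_{0i}$ for any fixed vertex $0$ of the simplex. Using $\sum\tau_i=1$ and $\sum\dd\tau_i=0$, we get
\[
\dd\alpha=\beta+\sum_i\dd\tau_i\wedge\lambda_i+\sum_j\lambda_j\wedge\dd\tau_j+\sum_{i,j}m_{ij}\,\dd\tau_i\wedge\dd\tau_j=\beta .
\]
The $3$-form $\lambda_i\wedge\beta$ is pulled back from $\Hy$, so it vanishes. Also $|m_{ij}|\le3\pi n3^n$. Hence on each tetrahedron $\Delta$,
\[
\Bigl|\int_\Delta\alpha\wedge\beta\Bigr|\le3\pi n3^n\sum_{j=0}^3\int_\Delta|\dd\tau_j\wedge\beta|.
\]
The map $(\tau_j,u)$ sends $\Delta$ into $[0,1]\times K$, where $K$ is the convex hull of four points of $\Hy$ and so has area at most $2\pi$. The fibers of this map are convex, so it is injective on its set of interior regular points. By change of variables, $\int_\Delta|\dd\tau_j\wedge\beta|\le2\pi$. Summing over $j$ and $\Delta$ and using \eqref{helicity} gives the bound. The last assertion follows by lifting a triangulation of $N$.
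\end{proof}

\section{Graph manifolds and their finite coverings}\label{S3}

\subsection{Coordinates, charges and the Euler operator}\label{S3.1}
The material of this subsection is standard; see \cite{LW,N1,DW1,DLW2}.

Let $N$ have property $(*)$. Orient each $F_v$ and each fiber $h_v$ so that $F_v\times\Sp^1$ has the orientation of $N$. We take the gluing maps to be linear in angular coordinates on the boundary tori. Let $p_v$ be the number of boundary components of $F_v$, so that $\chi_v=2g_v-2+p_v$.

Each JSJ torus gives two opposite oriented edges $e\colon v\to w$ and $\bar e\colon w\to v$ of the dual graph. Let $s_e$ be the oriented component of $\partial F_v$ in this torus $T_e$, and write
\begin{equation}\label{gluing}
h_w=\rho_eh_v-b_es_e\quad\text{in }H_1(T_e;\Z).
\end{equation}
Then $b_e\ne0$ is the intersection number $h_v\cdot h_w$ on $\partial\Sigma_v$, and $b_{\bar e}=b_e$. The charge of $\Sigma_v$ is $k_v=\sum_{e\colon v\to w}\rho_e/b_e$, where the sum is over all edges starting at $v$. Equivalently,
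\begin{equation}\label{charge}
\sum_{e\colon v\to w}h_w/b_e=k_vh_v\quad\text{in }H_1(\Sigma_v;\Q),
\end{equation}
each $h_w$ being taken on $T_e$. Reversing both $F_v$ and $h_v$ changes the sign of $b_e$ for the edges at $v$, and changes no charge. Reversing the orientation of $N$ while keeping the fibers changes the signs of all $b_e$ and all $k_v$.

The \emph{Euler operator} of \cite{DLW2} is the symmetric operator $E$ on $\R^V$ given by
\[
(E\xi)_v=k_v\xi_v-\sum_{e\colon v\to w}\xi_w/b_e .
\]

A $d$-fold covering $N'$ of $N$ again has property $(*)$, and we lift to it the orientations of the fibers. Primed letters $v',w',e'$ denote vertices and edges lying over $v,w,e$. Let $d_{v'}$, $d_{e'}$ and $f_{v'}$ be the degrees of the covering on $\Sigma_{v'}$, on $T_{e'}$ and on the fiber $h_{v'}$. For a fixed $v$, the $d_{v'}$ add up to $d$. For a fixed $e\colon v\to w$ and a fixed $v'$, the $d_{e'}$ of the edges over $e$ starting at $v'$ add up to $d_{v'}$. We have
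\begin{equation}\label{rules}
\chi_{v'}=\frac{d_{v'}}{f_{v'}}\,\chi_v,\qquad
b_{e'}=\frac{f_{v'}f_{w'}}{d_{e'}}\,b_e,\qquad
k_{v'}=\frac{d_{v'}}{f_{v'}^2}\,k_v .
\end{equation}
The first formula holds because $F_{v'}\to F_v$ has degree $d_{v'}/f_{v'}$. The second holds because $T_{e'}\to T_e$ multiplies intersection numbers by $d_{e'}$. The third is obtained by pushing \eqref{charge} forward from $\Sigma_{v'}$ to $\Sigma_v$.

The topological meaning of type I is due to Neumann. Related criteria are surveyed in \cite{BS}.

\begin{theorem}[\cite{N1}, {\cite[Theorem 2.1]{N2}}]\label{neumann}
Let $N$ have property $(*)$. Some finite covering of $N$ contains an embedded closed $\pi_1$-injective surface of negative Euler characteristic if and only if $H$ is not positive definite.
\end{theorem}

When no charge vanishes, the matrices called $P_-$ and $N$ in \cite{N2} are $-H_+$ and $-H_-$, in some order. When a charge vanishes, both $H$ and one of Neumann's matrices have a zero on the diagonal, and so are not definite.

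\subsection{Two constructions of finite coverings}
Let $N$ have property $(*)$. The following lemmas are variants of those in \cite[Section 3.2]{DW2}. We present $\pi_1F_v$ with generators $x_i,y_i,c_j$ and the relation $\prod[x_i,y_i]=c_1\cdots c_{p_v}$, where the $c_j$ are the boundary loops.

\begin{lemma}\label{characteristic}
For each odd $m\ge1$ there is a covering $N_m\to N$ of degree $m^2$, with the same dual graph and the same numbers $b_e$, $k_v$, $p_v$, in which each $\chi_v$ is replaced by $m\chi_v$.
\end{lemma}

\begin{proof}
Choose $l$ with $2l\equiv p_v \pmod m$. Let $\pi_1F_v$ act on $\Z/m$ as follows: each $c_j$ acts by $i\mapsto i+1$, $x_1$ by $i\mapsto i+l$, $y_1$ by $i\mapsto-i$, and the other generators trivially. This defines an $m$-fold covering of $F_v$ in which each boundary circle has connected preimage. Take its product with the $m$-fold covering of $\Sp^1$. Over each boundary torus $T$ we get the covering associated with $m\cdot\pi_1T$. So the gluing maps lift, and \eqref{gluing} holds upstairs with the same coefficients.
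\end{proof}

\begin{lemma}\label{wiring}
Let $\Omega$ be a finite set and $l\ge1$. For each oriented edge $e$, let $P_e$ be an $\Omega\times\Omega$ matrix of non-negative integers with all row sums equal to $l$, such that $P_{\bar e}=P_e^{\mathsf T}$. Then $N$ has a possibly disconnected covering of degree $l|\Omega|$, with pieces indexed by $V\times\Omega$, such that:
\begin{enumerate}
\item[(i)] the piece $(v,i)$ has charge $lk_v$, and its genus $g$ satisfies $2g-2=l(2g_v-2)$;
\item[(ii)] over $e\colon v\to w$ there are $P_e(i,j)$ edges from $(v,i)$ to $(w,j)$, each with intersection number $b_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Map $\pi_1F_v$ to $\Z/l$ by sending $x_1$ to $1$ and the other generators to $0$. Let the piece $(v,i)$ be the product of the corresponding covering of $F_v$ with $\Sp^1$. Its boundary contains $l$ homeomorphic copies of each boundary torus of $\Sigma_v$. All rows and columns of $P_e$ add up to $l$. So we can pair off the copies of $T_e$ on the two sides in such a way that $P_e(i,j)$ pairs join $(v,i)$ to $(w,j)$. Glue each pair by the original gluing map. The coefficients in \eqref{gluing} are unchanged, and (i) and (ii) follow.
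\end{proof}

\section{Proofs of the main results}\label{S4}

In Subsections \ref{S4.1}--\ref{S4.5}, $N$ is a closed non-trivial graph manifold with property $(*)$.

\subsection{Volumes and the Euler operator}\label{S4.1}
Call a $2$-form $\beta$ on $N$ \emph{basic} if on each $\Sigma_v$ it is the pull-back of a $2$-form $\beta_v$ on $F_v$ that vanishes near $\partial F_v$. Its \emph{flux} is the vector $\eta\in\R^V$ with $2\pi\eta_v=\int_{F_v}\beta_v$.

\begin{lemma}\label{basic}
Let $\beta$ be basic, with flux $\eta$.
\begin{enumerate}
\item[(i)] If $\beta=\dd\alpha$ and $2\pi\xi_v=\int_{h_v}\alpha$, then $E\xi=\eta$ and $\Hel(\beta)=4\pi^2\ip{\xi}{E\xi}$.
\item[(ii)] If $\eta=E\xi$, then $\beta$ has a primitive whose restriction to each fiber $\R/2\pi\Z$ of $\Sigma_v$ is $\xi_v\,\dd\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The form $\beta$ vanishes on vertical annuli and on the JSJ tori. So $\xi_v$ does not depend on the chosen fiber, and $\alpha$ is closed on each $T_e$. By \eqref{gluing},
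\begin{equation}\label{period}
\int_{s_e}\alpha=2\pi(\rho_e\xi_v-\xi_w)/b_e .
\end{equation}
Stokes' formula on $F_v$ now gives $\eta_v=(E\xi)_v$. Integration along the fibers gives $\int_{\Sigma_v}\alpha\wedge\beta=4\pi^2\xi_v\eta_v$.

(ii) The right sides of \eqref{period}, for the edges starting at $v$, add up to $\int_{F_v}\beta_v$. Hence $\beta_v$ has a primitive $\gamma_v$ which, near each $s_e$, is the constant multiple of the angular form with this period. Put $\alpha=\xi_v\,\dd\vartheta+\gamma_v$ on $\Sigma_v$. On both sides of $T_e$ this form has constant coefficients, and has periods $2\pi\xi_v$ and $2\pi\xi_w$ on $h_v$ and $h_w$. These classes span $H_1(T_e;\R)$, so the forms match.
\end{proof}

Part (i) of the next proposition is due to Derbez, Liu and Wang \cite{DLW2}, who state it for simplicial dual graphs. Part (ii) is close to their virtual existence theorem. They argue by deforming representations; we include a direct proof from \eqref{helicity}.

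\begin{proposition}\label{formula}
{\rm(i)} If $\phi\colon\pi_1N\to\PSL$ has torsion Euler class, then there is $\xi\in\R^V$ with
\[
\Vol(\phi)=4\pi^2\ip{\xi}{E\xi}\qquad\text{and}\qquad|(E\xi)_v|\le\chi_v\ \text{ for all }v.
\]

{\rm(ii)} If $\xi\in\R^V$ and each $(E\xi)_v$ is an integer of absolute value at most $2g_v-2$, then $4\pi^2\ip{\xi}{E\xi}$ is the volume of a representation of $\pi_1N$.
\end{proposition}

\begin{proof}
(i) Call $\Sigma_v$ \emph{central} if $\phi(h_v)=1$, and let $Y$ be the union of the other pieces. We first choose a smooth equivariant map $u$.

On a central piece, $\phi$ factors through $\pi_1F_v$. Decompose $F_v$ into triangles, with one vertex on each boundary circle and no other vertices. There are $2\chi_v+p_v$ triangles. Over $\Sigma_v$, let $u$ factor through an equivariant map $\widetilde F_v\to\Hy$ that sends each edge to the geodesic segment between the images of its ends, and that is independent of the normal coordinate in a collar of the boundary.

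If both sides of $T_e$ are central, then $\phi(\pi_1T_e)$ is finite, because $h_v$ and $h_w$ generate a subgroup of finite index. So it fixes a point of $\Hy$. We use this point and its translates as the images of the corresponding vertices on both sides. Then $u$ is locally constant near the preimage of $T_e$. Finally extend $u$ equivariantly over $Y$, and put $\beta=u^*\omega$.

Each component of the preimage in $\widetilde N$ of a non-central piece has its own fiber class in $\pi_1N$, with image $g\ne1$ under $\phi$. Consider the form $u^*\lambda_g$ on this component and on the adjacent collars. The fiber classes of adjacent components commute. By Lemma \ref{primitive}, these forms fit together and descend to a $1$-form $\lambda$ on a collar neighborhood of $Y$, with $\dd\lambda=\beta$. Let $\psi$ be a function supported in this neighborhood, equal to $1$ near $Y$, and depending only on the normal coordinate in the collars. Put
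\[
\mu=\psi\lambda,\qquad\beta'=\beta-\dd\mu .
\]
We have $\lambda\wedge\beta=0$, since this $3$-form is locally pulled back from $\Hy$. Hence $\mu\wedge\beta=\mu\wedge\dd\mu=0$, and
\[
\Hel(\beta')=\Hel(\beta)-2\int_N\mu\wedge\beta+\int_N\mu\wedge\dd\mu=\Vol(\phi).
\]

The form $\beta'$ is exact and basic, and it vanishes on $Y$. In a central piece, each triangle contributes at most $\pi$ to $|\int_{F_v}\beta|$. By Lemma \ref{primitive}, each boundary circle contributes at most $\pi$ to $|\int_{F_v}\dd\mu|$. So the flux of $\beta'$ at $v$ is at most $\chi_v+p_v$ in absolute value. By Lemma \ref{basic}(i), we have proved (i) with the weaker bound $|(E\xi)_v|\le\chi_v+p_v$.

Apply this weaker statement to the restriction of $\phi$ to the covering $N_m$ of Lemma \ref{characteristic}. The Euler operator is the same, and the volume is $m^2\Vol(\phi)$. Dividing the resulting vector by $m$, we obtain $\xi^{(m)}$ with
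\[
\Vol(\phi)=4\pi^2\ip{\xi^{(m)}}{E\xi^{(m)}},\qquad|(E\xi^{(m)})_v|\le\chi_v+p_v/m .
\]
We may take $\xi^{(m)}$ orthogonal to $\ker E$. The sequence is then bounded, and any accumulation point satisfies (i).

(ii) Let $\widehat F_v$ be the closed surface of genus $g_v$. There is a representation $\pi_1\widehat F_v\to\PSL$ with Euler number $(E\xi)_v$, since every integer of absolute value at most $2g_v-2$ occurs \cite{Wo,Go}. Choose a degree one map $F_v\to\widehat F_v$ collapsing a neighborhood of $\partial F_v$ to the base point. Together with the projections $\Sigma_v\to F_v$, these maps define a map $N\to\bigvee_v\widehat F_v$. Pull back to $N$ the free product of the representations, together with an equivariant map to $\Hy$. The resulting form $u^*\omega$ is basic with flux $E\xi$. By Lemma \ref{basic} it is exact, with helicity $4\pi^2\ip{\xi}{E\xi}$.
\end{proof}

For a finite covering $N'$ of $N$, with vertex set $V'$, define a symmetric operator $L$ on $\R^{V'}$ by
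\[
(Lx)_{v'}=d_{v'}k_vx_{v'}-\sum_{e'\colon v'\to w'}d_{e'}x_{w'}/b_e .
\]
Apply Proposition \ref{formula}(i) to $N'$, substitute $\xi_{v'}=f_{v'}x_{v'}$, and use \eqref{rules}. This gives:

\begin{corollary}\label{weighted}
There is $x\in\R^{V'}$ such that $SV(N')=4\pi^2|\ip{x}{Lx}|$ and $|(Lx)_{v'}|\le d_{v'}\chi_v$ for all $v'$.
\end{corollary}

\subsection{From matrices to representations}
A \emph{system of size $n$ and denominator $q$} on $N$ is a family $B$ of $n\times n$ matrices $B_e$, indexed by the oriented edges, such that:
\begin{itemize}
\item the entries of $B_e$ lie in $\frac1q\Z$, and $B_{\bar e}=B_e^{\mathsf T}$;
\item $\sum_j|B_e(i,j)|\le1$ for all $e$ and $i$.
\end{itemize}
It defines a symmetric operator $E_B$ on $(\R^n)^V$ by
\[
(E_B\xi)_v=k_v\xi_v-\sum_{e\colon v\to w}B_e\xi_w/b_e .
\]
For $n=1$ this is essentially a symmetric \emph{reduction} of the decomposition matrix, in the sense of \cite{N2}.

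\begin{proposition}\label{realize}
Let $B$ be a system of size $n$ and denominator $q$. Let $\xi\in(\R^n)^V$ and $\eta=E_B\xi$. Suppose that the entries of each $\eta_v$ are integers of absolute value at most $2g_v-2$. Then
\[
CSV(N)\ge\frac{4\pi^2}{n}\,|\ip{\xi}{\eta}|\qquad\text{and}\qquad SV_N(4qn)\ge8\pi^2q\,|\ip{\xi}{\eta}| .
\]
\end{proposition}

\begin{proof}
The integer matrix $(q|B_e(i,j)|)$ has all row and column sums at most $q$. The total deficit of its rows equals that of its columns. So we can add a matrix $R_e$ of non-negative integers to make all these sums equal to $q$, and we can do so with $R_{\bar e}=R_e^{\mathsf T}$. On $\Omega=\{1,\dots,n\}\times\{\pm1\}$ put
\[
P_e\bigl((i,\sigma),(j,\tau)\bigr)=2q\max\{\sigma\tau B_e(i,j),0\}+R_e(i,j).
\]
Then $P_{\bar e}=P_e^{\mathsf T}$, the row sums of $P_e$ equal $2q$, and
\begin{equation}\label{odd}
\sum_{\tau=\pm1}\tau\,P_e\bigl((i,\sigma),(j,\tau)\bigr)=2q\,\sigma B_e(i,j).
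\end{equation}
Lemma \ref{wiring}, with $l=2q$, gives a possibly disconnected covering of degree $4qn$. Let $E'$ be its Euler operator, and put $\xi'_{(v,i,\sigma)}=\sigma\xi_v(i)$. By \eqref{odd},
\[
(E'\xi')_{(v,i,\sigma)}=2q\,\sigma\eta_v(i).
\]
This is an integer of absolute value at most $2q(2g_v-2)$. So Proposition \ref{formula}(ii) applies to each component of the covering. The resulting volumes add up to $4\pi^2\ip{\xi'}{E'\xi'}=16\pi^2q\ip{\xi}{\eta}$, while the degrees of the components add up to $4qn$. Hence some component $N'$, of degree $D\le4qn$, satisfies
\[
SV(N')/D\ge4\pi^2|\ip{\xi}{\eta}|/n .
\]
This proves the first inequality. The second follows from Lemma \ref{growth}(iii), because $b_1(N')>0$ and $D\lfloor4qn/D\rfloor\ge2qn$.
\end{proof}

\subsection{Linear growth}

\begin{proof}[Proof of Theorem \ref{matrix} in type {\rm I}]
No charge vanishes, since $H$ is positive definite. Put $\Phi_\pm=\ip{\chi_\pm}{H_\pm^{-1}\chi_\pm}$. At least one of these two numbers is positive. By Lemma \ref{growth}(iii), it suffices to prove that $CSV(N)=4\pi^2\max\{\Phi_+,\Phi_-\}$.

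\emph{Upper bound.} Let $N'$ be a $d$-fold covering and let $x$ be given by Corollary \ref{weighted}. Write $x=x^++x^-$, with $x^\pm$ supported over $V_\pm$, and put
\[
Q_\pm=\pm\ip{x^\pm}{Lx^\pm},\qquad y_v=\Bigl(\frac1d\sum_{v'\text{ over }v}d_{v'}x_{v'}^2\Bigr)^{1/2}.
\]
Let $y_\pm$ be the restriction of $y$ to $V_\pm$. For each vertex $v$ and each edge $e\colon v\to w$, the Cauchy--Schwarz inequality gives
\[
\sum_{v'\text{ over }v}d_{v'}|x_{v'}|\le d\,y_v,\qquad\sum_{e'\text{ over }e}d_{e'}|x_{v'}x_{w'}|\le d\,y_vy_w .
\]
It follows that
\[
|\ip{x^\pm}{Lx}|\le d\,\ip{\chi_\pm}{y_\pm},\qquad Q_\pm\ge d\,\ip{y_\pm}{H_\pm y_\pm}\ge0 .
\]
Since $\ip{x}{Lx}=Q_++2\ip{x^+}{Lx^-}-Q_-$, we obtain for each sign
\begin{align*}
\pm\ip{x}{Lx}&=\pm2\ip{x^\pm}{Lx}-Q_+-Q_-\\
&\le d\,\bigl(2\ip{\chi_\pm}{y_\pm}-\ip{y_\pm}{H_\pm y_\pm}\bigr)\le d\,\Phi_\pm .
\end{align*}
The last step is completion of the square. Thus $SV(N')\le4\pi^2d\max\{\Phi_+,\Phi_-\}$.

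\emph{Lower bound.} Fix a sign. On the covering $N_m$ of Lemma \ref{characteristic}, define a system of size $1$ by $B_e=\pm\sgn b_e$ if both ends of $e$ lie in $V_\pm$, and $B_e=0$ otherwise. Then $E_B$ preserves $\R^{V_\pm}$ and acts on it as $\pm H_\pm$. Define $\eta\in\R^{V_\pm}$ by $\eta_v=m\chi_v-p_v$. This is $2g-2$, where $g$ is the genus of the piece $v$ of $N_m$. Proposition \ref{realize}, with $\xi=\pm H_\pm^{-1}\eta$, gives
\[
m^2\,CSV(N)=CSV(N_m)\ge4\pi^2\ip{\eta}{H_\pm^{-1}\eta}.
\]
Dividing by $m^2$ and letting $m\to\infty$, we get $CSV(N)\ge4\pi^2\Phi_\pm$.
\end{proof}

\subsection{Cubic growth}
We use the following form of the Perron--Frobenius theorem. If a symmetric matrix has non-positive off-diagonal entries, and its non-zero off-diagonal entries define a connected graph, then its least eigenvalue is simple and has an eigenvector with positive entries.

Call $N$ \emph{positive} if all $b_e>0$ and $Ea=0$ for some $a\in\R^V$ with positive entries. In that case put $c_e=a_va_w/b_e>0$ for $e\colon v\to w$. Then $k_va_v^2=\sum_{e\colon v\to w}c_e$, so all charges are positive and $E=H$. For a finite covering $N'$ and $x_{v'}=a_vy_{v'}$, the same relation gives the following identity (compare \cite[Section 3]{N2}):
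\begin{equation}\label{squares}
\ip{x}{Lx}=\sum_{\{e',\bar e'\}}d_{e'}c_e\,(y_{v'}-y_{w'})^2 .
\end{equation}
The sum is over the unoriented edges.

\begin{lemma}\label{positive}
A positive manifold has type {\rm II}. A manifold of type {\rm II} has a covering of degree at most $2$ which is positive for suitable orientations.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{squares} with $N'=N$. For the second, orient $N$ so that $V=V_+$. By the Perron--Frobenius theorem, $Ha=0$ for some $a$ with positive entries. Apply Lemma \ref{wiring} with $l=1$ and $\Omega=\{\pm1\}$, where $P_e$ is the permutation matrix of multiplication by $\sgn b_e$. Reverse the fiber and the base in each piece $(v,-1)$. All intersection numbers become $|b_e|$, and the charges do not change. So the pull-back of $a$ lies in the kernel of the Euler operator of each component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix} in type {\rm II}]
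By Lemmas \ref{positive} and \ref{growth}(ii), we may assume that $N$ is positive.

\emph{Upper bound.} Let $N'$ be a $d$-fold covering and let $x$ be given by Corollary \ref{weighted}. Write $x_{v'}=a_vy_{v'}$ and $Q=\ip{x}{Lx}\ge0$. Adding a constant to $y$ changes neither $Lx$ nor $Q$, so we may assume that $y$ vanishes at some vertex. Every other vertex is joined to this one by a simple path with at most $d|V|$ edges. With $c=\min c_e$, identity \eqref{squares} and the Cauchy--Schwarz inequality give $\max|y_{v'}|\le(d|V|Q/c)^{1/2}$. Therefore
\[
Q\le\sum_{v'}a_v|y_{v'}|\,d_{v'}\chi_v\le d\,\ip{a}{\chi}\,(d|V|Q/c)^{1/2},
\]
that is, $Q\le c^{-1}|V|\ip{a}{\chi}^2d^3$.

\emph{Lower bound.} Let $J$ be the $n\times n$ matrix with $J(i,j)=\frac12$ if $|i-j|=1$, and $0$ otherwise. Its operator norm is $\cos\frac{\pi}{n+1}<1$. Fix an edge $e_0\colon v_0\to w_0$. Put $B_{e_0}=B_{\bar e_0}=J$, and $B_e=I$ for the other edges. This is a system of size $n$ and denominator $2$. For $\zeta_v=a_vy_v$ with $y_v\in\R^n$, we have
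\[
\ip{\zeta}{E_B\zeta}=\sum_{\{e,\bar e\}}c_e\bigl(|y_v|^2+|y_w|^2-2\ip{y_v}{B_ey_w}\bigr).
\]
Each term is non-negative. If all of them vanish, then $y_{v_0}=y_{w_0}=0$ and $y_v=y_w$ along every other edge, so $y=0$. Hence $E_B$ is positive definite.

Let $\eta_{v_0}=(1,\dots,1)$, let $\eta_v=0$ for $v\ne v_0$, and put $\xi=E_B^{-1}\eta$. Define $t\in\R^n$ by $t_i=i(n+1-i)$. Then $(I-J)t=(1,\dots,1)$ and $\Theta:=\sum t_i\ge n^3/6$. For $\zeta_v=a_vt$ we get $\ip{\zeta}{E_B\zeta}=2c_{e_0}\Theta$ and $\ip{\zeta}{\eta}=a_{v_0}\Theta$. The Cauchy--Schwarz inequality for $E_B$ gives
\[
\ip{\xi}{\eta}\ge\frac{\ip{\zeta}{\eta}^2}{\ip{\zeta}{E_B\zeta}}\ge\frac{a_{v_0}^2}{12c_{e_0}}\,n^3 .
\]
By Proposition \ref{realize}, $SV_N(8n)$ is at least a positive constant times $n^3$. Since $SV_N$ is non-decreasing, this completes the proof.
\end{proof}

\subsection{Exponential growth}\label{S4.5}
In type III there is a singular system in which one row is not saturated.

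\begin{lemma}\label{slack}
If $N$ has type {\rm III}, then there are a system $C$ of some size $r$, a vector $a\in(\R^r)^V$ and an edge $e_0\colon v_0\to w_0$ such that
\[
E_Ca=0,\qquad a_{v_0}(1)\ne0,\qquad\sum_j|C_{e_0}(1,j)|<1 .
\]
\end{lemma}

\begin{proof}
If some $k_{v_0}$ is zero, take $r=1$ and all $C_e=0$. Let $a$ be the indicator of $v_0$, and let $e_0$ be any edge starting at $v_0$.

Now suppose that no charge is zero. Keep only the edges $e\colon v\to w$ with $k_vk_w>0$. The components of the resulting graph split $H$ into diagonal blocks. As $H$ is not positive definite, some component $U$ has a block $H_U$ with least eigenvalue $\nu\le0$. There are two cases.
\begin{itemize}
\item If $\nu<0$, a rational approximation of the Perron--Frobenius eigenvector is a positive vector $x\in\Q^U$ such that all entries of $H_Ux$ are negative. Let $e_0$ be any edge starting in $U$.
\item If $\nu=0$, the kernel of $H_U$ is spanned by a positive vector $x\in\Q^U$. Here $U\ne V$, because $N$ does not have type II. Let $e_0$ be an edge from $U$ to $V\setminus U$.
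\end{itemize}
For $v\in U$, define a rational number $\kappa_v$ by
\[
|k_v|x_v=\kappa_v\sum_{e\colon v\to w,\ w\in U}x_w/|b_e| .
\]
Then $0<\kappa_v\le1$, and $\kappa_v<1$ in the first case. Choose an integer $K>0$ such that all the $m_v=K/\kappa_v$ are integers, and let $r=\max m_v$. Let $\mathbf 1_v\in\R^r$ have its first $m_v$ entries equal to $1$ and the others equal to $0$. Put $a_v=x_v\mathbf 1_v$ for $v\in U$, and $a_v=0$ otherwise. If both ends of $e\colon v\to w$ lie in $U$, put
\[
C_e=\sgn(k_vb_e)\,\frac{\kappa_v\kappa_w}{K}\,\mathbf 1_v\mathbf 1_w^{\mathsf T},
\]
and otherwise put $C_e=0$.

The charges have constant sign on $U$, so $C_{\bar e}=C_e^{\mathsf T}$. For an edge within $U$, each non-zero row of $C_e$ has absolute sum $\kappa_v$, and $C_e\mathbf 1_w=\sgn(k_vb_e)\kappa_v\mathbf 1_v$. Hence $C$ is a system, and $E_Ca=0$ by the definition of $\kappa_v$. Finally $a_{v_0}(1)=x_{v_0}>0$, and the first row of $C_{e_0}$ either vanishes or has absolute sum $\kappa_{v_0}<1$.
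\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix} in type {\rm III}]
The upper bound is Proposition \ref{upper}. For the lower bound, take $C$, $a$ and $e_0$ from Lemma \ref{slack}. Write $b=b_{e_0}$, $k=k_{w_0}$ and $a_0=a_{v_0}(1)$. Fix a rational $\varepsilon>0$ with $3\varepsilon+\sum_j|C_{e_0}(1,j)|\le1$. Denote standard basis vectors by $\delta_i$.

Let $Z$ be the $n\times n$ matrix with $1$ on the diagonal, $-2$ just below the diagonal, and $0$ elsewhere. Its absolute row and column sums are at most $3$, and
\[
Z^{-1}\delta_1=(1,2,4,\dots,2^{n-1}).
\]
We define a system $B$ on $(\R^r\otimes\R^n)\oplus\R^n$. For $X=\sum_i\delta_i\otimes X_i$ and $z\in\R^n$, put
\begin{align*}
B_{e_0}(X,z)&=\bigl((C_{e_0}\otimes I)X+\varepsilon\,\delta_1\otimes Zz,\ 0\bigr),\\
B_{\bar e_0}(X,z)&=\bigl((C_{\bar e_0}\otimes I)X,\ \varepsilon Z^{\mathsf T}X_1\bigr),\\
B_e(X,z)&=\bigl((C_e\otimes I)X,\ 0\bigr)\qquad\text{for }e\ne e_0,\bar e_0 .
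\end{align*}
By the choice of $\varepsilon$ this is a system. Its size is $(r+1)n$, and it has a denominator $q$ independent of $n$.

For $t,z\in\R^n$, put $\xi_{w_0}=(a_{w_0}\otimes t,z)$, and $\xi_v=(a_v\otimes t,0)$ for $v\ne w_0$. Recall that $v_0\ne w_0$ by $(*)$. Since $E_Ca=0$, the vector $\eta=E_B\xi$ vanishes except at these two vertices, where
\[
\eta_{v_0}=\Bigl(-\frac\varepsilon b\,\delta_1\otimes Zz,\ 0\Bigr),\qquad
\eta_{w_0}=\Bigl(0,\ kz-\frac{\varepsilon a_0}b\,Z^{\mathsf T}t\Bigr).
\]
Take $z=-(b/\varepsilon)Z^{-1}\delta_1$, so that $|z_n|\ge2^{n-1}$. Given $\sigma=\pm1$, choose $t$ with
\[
kz-\frac{\varepsilon a_0}b\,Z^{\mathsf T}t=\sigma\delta_n .
\]
This is possible because $a_0\ne0$ and $Z$ is invertible. Now $\eta$ has exactly two non-zero entries, both of absolute value $1$, and
\[
\ip{\xi}{\eta}=-\frac{\varepsilon a_0}b\ip{Z^{\mathsf T}t}{z}+\sigma z_n=2\sigma z_n-k|z|^2 .
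\]
For one of the two values of $\sigma$, this has absolute value at least $2|z_n|\ge2^n$. Proposition \ref{realize} gives
\[
SV_N\bigl(4q(r+1)n\bigr)\ge2^n\qquad\text{for all }n\ge1 .
\]
Since $SV_N$ is non-decreasing, $N$ has exponential growth.
\end{proof}

\subsection{Topological conclusions}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N_0$ be a finite covering of $N$ with property $(*)$. By Theorem \ref{matrix} and Lemma \ref{growth}, it suffices to show that cases (1) and (2) hold exactly when $N_0$ has type I and type II respectively. For case (1) this is Theorem \ref{neumann}.

For case (2), consider the mapping torus of a product of powers of Dehn twists along disjoint curves. Cut along the tori lying over the curves, it becomes a union of products of a surface with the base circle. Orient the fibers of these products by the base circle. The two fibers on the torus over a curve $\gamma$ differ by the multiple of $\gamma$ given by the twist. So their intersection number $b_e$ is the exponent of the twist, up to a sign that depends only on conventions.

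Suppose that $N$ is finitely covered by the mapping torus of a coherent multitwist. Let $N_1$ be a common finite covering of this mapping torus and of $N_0$, with the fibers oriented by the base circle. It has property $(*)$. Coverings preserve the signs of intersection numbers, so we may orient $N_1$ so that all its $b_e$ are positive. The angular form of the base circle pulls back to a closed form with positive periods $2\pi a_v$ on the fibers. Lemma \ref{basic}(i), with $\beta=0$, gives $Ea=0$. So $N_1$ is positive, and has type II by Lemma \ref{positive}. Then $N_1$, and hence $N_0$, has cubic growth. By Theorem \ref{matrix}, $N_0$ has type II.

Conversely, suppose that $N_0$ has type II. By Lemma \ref{positive} we may assume that it is positive. Lemma \ref{basic}(ii), with $\beta=0$ and $\xi=a$, gives a closed $1$-form which is positive on all the Seifert fibers. A nearby closed form with rational periods has the same property. As in \cite{Ti}, it defines a fibration of $N_0$ over the circle, with connected fiber $S$ transverse to all the Seifert fibers.

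Each component of $S\cap\Sigma_v$ covers $F_v$, and so has negative Euler characteristic. Hence the curves in which $S$ meets the JSJ tori are essential and pairwise non-isotopic. The first return map along the Seifert fibers is periodic on each $S\cap\Sigma_v$. So some power of the monodromy is a product of powers of twists along these curves. Its mapping torus covers $N_0$, and by \eqref{rules} all its numbers $b_{e'}$ are positive. The multitwist is therefore coherent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simplicial}]
The upper bound is Proposition \ref{upper}. Let $F$ have genus $2$ and one boundary circle. Let $P$ be obtained from two copies of $F\times\Sp^1$ by a gluing that exchanges $\partial F$ and the fiber. Both charges are zero, so $P$ has type III and exponential growth.

Sun \cite{Su} proved that, given closed oriented $3$-manifolds $N$ and $P$ with $\|N\|>0$, some finite covering $N'$ of $N$ admits a degree one map to $P$. If $D=[N':N]$, Lemma \ref{growth} gives $SV_N(Dd)\ge SV_{N'}(d)\ge SV_P(d)$.
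\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
By geometrization, a closed prime $3$-manifold has positive simplicial volume, or is a non-trivial graph manifold, or has one of the seven non-hyperbolic geometries. The first two cases are Theorems \ref{simplicial} and \ref{main}. For six of the seven geometries $SV$ vanishes \cite{BG1,BG2}, and finite coverings have the same geometry. An $\SLt$-manifold is finitely covered by a circle bundle with Euler number $e\ne0$ over a closed orientable surface $F$ with $\chi(F)<0$. The Seifert volume of such a bundle is $4\pi^2\chi(F)^2/|e|$ \cite{BG2}, which is multiplicative under coverings. So the growth is linear.

Now let $N$ be the connected sum of prime manifolds $N_1,\dots,N_s$. It maps with degree one to each $N_i$, so $SV_N\ge SV_{N_i}$. A $d$-fold covering of $N$ is a connected sum of copies of $\Sp^2\times\Sp^1$ and of coverings of the $N_i$, whose degrees add up to $d$ for each $i$. Volumes of representations add under connected sums, as one sees from \eqref{helicity} by taking $u$ locally constant near the spheres. The bounds $0$, $Cd$, $Cd^3$ and $C^d$, with $C\ge2$, are superadditive in $d\ge1$. So if one of them holds for all the $SV_{N_i}$, then $s$ times that bound holds for $SV_N$.
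\end{proof}

\begin{proof}[Proof of Corollary \ref{degrees}]
(a) Fix a $D$-fold covering $N'$ of $N$ with $SV(N')>0$. Given $f\colon M\to N$, the components $M_j$ of the pull-back of $N'$ have $Dn$ tetrahedra in total. They map to $N'$ with degrees whose sum is $\deg f$. By \eqref{degree} and Proposition \ref{upper},
\[
|\deg f|\,SV(N')\le\sum_jSV(M_j)\le24\pi^2(Dn)^23^{Dn}.
\]

(b) This follows from Theorem \ref{main} and Lemma \ref{growth}(i).
\end{proof}

\begin{thebibliography}{DLSW}

\bibitem[A]{A} V. I. Arnold, \emph{The asymptotic Hopf invariant and its applications}, Selecta Math. Soviet. 5 (1986), 327--345.

\bibitem[BG1]{BG1} R. Brooks, W. Goldman, \emph{The Godbillon--Vey invariant of a transversely homogeneous foliation}, Trans. Amer. Math. Soc. 286 (1984), 651--664.

\bibitem[BG2]{BG2} R. Brooks, W. Goldman, \emph{Volumes in Seifert space}, Duke Math. J. 51 (1984), 529--545.

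\bibitem[BS]{BS} S. Buyalo, P. Svetlov, \emph{Topological and geometric properties of graph-manifolds}, St. Petersburg Math. J. 16 (2005), 297--340.

\bibitem[DLSW]{DLSW} P. Derbez, Y. Liu, H. Sun, S. Wang, \emph{Positive simplicial volume implies virtually positive Seifert volume for $3$-manifolds}, Geom. Topol. 21 (2017), 3159--3190.

\bibitem[DLW1]{DLW1} P. Derbez, Y. Liu, S. Wang, \emph{Chern--Simons theory, surface separability, and volumes of $3$-manifolds}, J. Topol. 8 (2015), 933--974.

\bibitem[DLW2]{DLW2} P. Derbez, Y. Liu, S. Wang, \emph{Volume of Seifert representations for graph manifolds and their finite covers}, arXiv:2006.14770.

\bibitem[DW1]{DW1} P. Derbez, S. Wang, \emph{Finiteness of mapping degrees and $\mathrm{PSL}(2,\R)$-volume on graph manifolds}, Algebr. Geom. Topol. 9 (2009), 1727--1749.

\bibitem[DW2]{DW2} P. Derbez, S. Wang, \emph{Graph manifolds have virtually positive Seifert volume}, arXiv:0909.3489.

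\bibitem[Go]{Go} W. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988), 557--607.

\bibitem[LW]{LW} J. Luecke, Y.-Q. Wu, \emph{Relative Euler number and finite covers of graph manifolds}, Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2.1 (1997), 80--103.

\bibitem[N1]{N1} W. D. Neumann, \emph{Commensurability and virtual fibration for graph manifolds}, Topology 36 (1997), 355--378.

\bibitem[N2]{N2} W. D. Neumann, \emph{Immersed and virtually embedded $\pi_1$-injective surfaces in graph manifolds}, Algebr. Geom. Topol. 1 (2001), 411--426.

\bibitem[Su]{Su} H. Sun, \emph{Virtual domination of $3$-manifolds II}, arXiv:2110.10653.

\bibitem[Ti]{Ti} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970), 153--154.

\bibitem[Wh]{Wh} H. Whitney, \emph{Geometric Integration Theory}, Princeton University Press, 1957.

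\bibitem[Wo]{Wo} J. Wood, \emph{Bundles with totally disconnected structure group}, Comment. Math. Helv. 46 (1971), 257--273.

\end{thebibliography}

\end{document}
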